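\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\oH}{\widehat H}
\newcommand{\vP}{\boldsymbol P}
\newcommand{\ve}{\boldsymbol e}
\newcommand{\vh}{\boldsymbol h}

\begin{document}

\begin{center}{\Large\bf The optimal rate of the combinatorial search for the effective Hamiltonian on the $n$-torus}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf R\'esum\'e}\end{center}
L'algorithme combinatoire de Wolansky \`a $j$ points approche le hamiltonien effectif avec une erreur $o(1/j)$. Cette vitesse est optimale pour les potentiels continus si $n\ge2$, et pour les potentiels $C^\infty$ si $n\ge12$.

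\begin{center}{\bf Abstract}\end{center}
Wolansky proved that the effective Hamiltonian of a continuous potential on $\T^n$ is the limit of a search over $j$ points and their permutations. We show that the error is $o(1/j)$ and that, for every $n\ge2$, no better rate holds. For $n\ge12$ no better rate holds even for $C^\infty$ potentials. The proof produces a $C^\infty$ metric on $\T^{12}$ whose stable norm has a corner at a completely irrational class. This disproves Mather's differentiability conjecture for $C^\infty$ Lagrangians.

\tableofcontents

\section{Overview}
\subsection{Motivation}
In [W], Wolansky attaches to a probability measure $\mu$ on $\T^n=\R^n/\Z^n$ and a vector $\vP\in\R^n$ the Dirichlet energy
$$F(\mu,\vP)=\frac12\inf_{\phi\in C^1(\T^n)}\int|\nabla\phi+\vP|^2d\mu .$$
He relates it to weak KAM theory and to the optimal transport of $\mu$ onto itself. His final result, Theorem~4.6 of [W], turns this relation into an algorithm for the effective Hamiltonian. That theorem gives convergence without a rate. Here we find the optimal rate.

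\subsection{The effective Hamiltonian and the search}
For $\Xi\in C(\T^n)$ the effective Hamiltonian is
\begin{equation}\label{infmax}
\oH_\Xi(\vP)=\sup_\mu\Big(F(\mu,\vP)+\int\Xi\,d\mu\Big)
=\inf_{\phi\in C^1(\T^n)}\max_{\T^n}\Big(\frac12|\nabla\phi+\vP|^2+\Xi\Big),
\end{equation}
the two expressions being equal by the minimax theorem. Fix $T>0$ and set
\begin{align*}
A(x,y)&=\inf\Big\{\frac1T\int_0^T\Big(\frac12|\dot\gamma-\vP|^2-\Xi(\gamma)\Big)dt\ ;\ \gamma(0)=x,\ \gamma(T)=y\Big\},\\
D^T_{\vP}(j,\Xi)&=\min_{x_1,\dots,x_j\in\T^n}\ \min_{\sigma}\ \frac1j\sum_{i=1}^jA(x_i,x_{\sigma(i)}),
\end{align*}
where $\sigma$ runs over the permutations of $\{1,\dots,j\}$.\footnote{The factor $1/j$, the mass of an atom, is omitted in the corresponding display of [W].} The error of the search is
$$E_j:=\oH_\Xi(\vP)-\Big(\frac{|\vP|^2}2-D^T_{\vP}(j,\Xi)\Big),$$
and Theorem~4.6 of [W] states that $E_j\to0$.

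\subsection{Objectives}
\begin{description}
\item[I.] {\it To find a rate for $E_j$ under the hypotheses of {\rm[W]} alone.}
\item[II.] {\it To show that this rate is optimal, dimension by dimension.}
\item[III.] {\it To decide whether smoothness of $\Xi$ gives a better rate.}
\end{description}

\section{Lagrangian dynamics on the torus}
\subsection{Loops and their action}
Write $\oH=\oH_\Xi(\vP)$, and note that $\oH\ge\max\Xi$. The action of a curve is
$$\A(\gamma)=\int\Big(\frac12|\dot\gamma|^2-\vP\cdot\dot\gamma-\Xi(\gamma)+\oH\Big)dt .$$
We use the basic fact of weak KAM theory, which holds for continuous $\Xi$ (see [TY, Section~2]). There is a Lipschitz function $v$ on $\T^n$ such that
\begin{equation}\label{dom}
\A(\gamma|_{[t,t']})\ge v(\gamma(t'))-v(\gamma(t))
\end{equation}
for all curves, and there is a Lipschitz curve $\gamma_0:\R\to\T^n$ giving equality on every interval.

Let $S(t)$ be the infimum of $\A$ over loops of duration $t$. By (\ref{dom}), $S\ge0$. A cycle of $\sigma$ of length $i$ gives a loop of duration $iT$, and sampling such a loop gives a cycle. Hence
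\begin{equation}\label{cycles}
jT\,E_j=\min\Big\{\sum_kS(j_kT)\ ;\ j_k\in\mathbb N,\ \sum_kj_k=j\Big\}.
\end{equation}

For $\Xi\in C^2$, Fathi [F] proved that the minimal action $h_t(x,y)$ between two points converges uniformly as $t\to\infty$. The limit $h$ vanishes at some point of the diagonal. With (\ref{cycles}) this gives $E_j=o(1/j)$. Large time convergence for continuous Hamiltonians is treated in [DS]. Objective~I is therefore close to known facts, and our main contribution concerns II and III.

The rates known to us need further structure or concern other schemes. Chen and Zhu [CZ] prove $\|h_t-h\|_\infty=O(1/t)$ when the Aubry set consists of finitely many hyperbolic orbits. Bressaud and Quas [BQ] show that, for Lipschitz functions on a shift space, periodic orbits approximate the minimal average faster than any power of the period. Camilli and Mendico [CM] give an error bound for a grid scheme.

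\subsection{Corners of the stable norm}
The stable norm of a $\Z^n$-periodic metric with distance $d$ is $\|z\|=\lim_{k\to\infty}d(0,kz)/k$. Mather's $\beta$-function of the geodesic Lagrangian is $\|z\|^2/2$. A class $z$ is {\it completely irrational} if $1,z_1,\dots,z_n$ are independent over $\mathbb Q$.

In the plane the stable norm is differentiable in irrational directions. This goes back to Mather [Mat] and Bangert [Ba], and Tran and Yu [TY] proved it for continuous conformal factors. Burago, Ivanov and Kleiner [BIK] showed that it fails in higher dimension. Their examples are the closest earlier work to ours. They have finite smoothness $C^k$, in a dimension that grows with $k$. For $C^\infty$ Lagrangians, Mather conjectured a general differentiability property, recorded in [Mas, Section~1]. It includes the differentiability of $\beta$ at every completely irrational class. We know of no earlier $C^\infty$ counterexample.

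\section{An overview of the main results}
\subsection{List of symbols and definitions}
\begin{enumerate}
\item $\ve_1,\dots,\ve_n$ is the standard basis. Curves are lifted to $\R^n$ when convenient.
\item For a loop $\gamma$, $z\in\Z^n$ is its homology class and $|\gamma|$ its Euclidean length.
\item $C$ and $c$ denote positive constants that may change from line to line. They may depend on $\Xi,\vP,T$.
\item $L=10^6$, $\lambda=2L+1$ and $B=10^3\lambda^2$. Note that $96B\le L^3$.
\item For $\theta=(\theta_1,\theta_2,\dots)\in\{0,1\}^{\mathbb N}$,
$$\omega(\theta)=2\sum_{k\ge1}\theta_k(2B)^{-k},\qquad \omega'(\theta)=2\sum_{k\ge1}\theta_k6^{-k}.$$
\end{enumerate}

\subsection{The rate of the search}
The bounds on $E_j$ are as follows.
\begin{center}
\begin{tabular}{l|l|l}
 & $\Xi\in C(\T^n)$ & $\Xi\in C^\infty(\T^n)$\\ \hline
$n=1$ & $O(j^{-2})$, optimal & $O(j^{-2})$, optimal\\
$n=2$ & $o(1/j)$, optimal & $O(j^{-4/3})$\\
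$3\le n\le11$ & $o(1/j)$, optimal & $o(1/j)$\\
$n\ge12$ & $o(1/j)$, optimal & $o(1/j)$, optimal
\end{tabular}
\end{center}

\subsection{The smooth example}
The lower bounds come from potentials for which every loop pays in proportion to its deviation $|z_2-\omega z_1|$ from a Liouville slope $\omega$. The difficulty is that a jump of size $\delta$ between two orbits costs only about $\delta^2$.

We store the phase of the rotation by $\omega$ as a string of digits, carried by the discs of a Tower of Hanoi. Each peg is encoded by a point of $\R^3$. The $k$-th disc is never buried deeper than $k$, so changing its digit costs about $\lambda^{-2k}$. Three dimensions leave room for a base $B\gg\lambda^2$, so this cost exceeds the weight $B^{-k}$ of the digit. Every disc is also inspected regularly, which rules out a slow and cheap drift. The motion is affine on finitely many boxes, and this is why the potential can be $C^\infty$.

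Several ingredients are borrowed. The encoding of piles by affine maps is that of Moore [Mo]. The pointers that drive the discs resemble those of loopless Gray codes [BER]. A counter that keeps its low digits near the head and visits the high ones at exponentially spaced times appears in Seiferas and Vit\'anyi [SV]. Making a given flow action-minimizing by completing a square is Ma\~n\'e's device [Man].

\section{Detailed description of the main results}
\subsection{The optimal rate}
\begin{theorem}\label{upper}
For every $\Xi\in C(\T^n)$, $\vP\in\R^n$ and $T>0$, we have $E_j\ge0$ and $jE_j\to0$.
\end{theorem}

The next theorem is our main result. It holds even if one keeps the best of the first $j$ searches.

\begin{theorem}\label{lower}
Let $n\ge2$, and let $r_j>0$ be any sequence tending to $0$. There is $\Xi\in C(\T^n)$ such that, for $\vP=\ve_1$ and every $T>0$,
$$\limsup_{j\to\infty}\ \frac j{r_j}\,\min_{i\le j}E_i=\infty .$$
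If $n\ge12$, then $\Xi$ can be chosen in $C^\infty(\T^n)$.
\end{theorem}

Both statements in Theorem~\ref{lower} need a restriction on the dimension.

\begin{theorem}\label{low}
{\rm(i)} If $n=1$ and $\Xi$ is continuous, then $E_j=O(j^{-2})$, and the exponent is optimal.
{\rm(ii)} If $n=2$ and $\Xi\in C^2(\T^2)$, then $E_j=O(j^{-4/3})$.
\end{theorem}

\noindent{\bf Open problems:} {\it Does Theorem~\ref{lower} hold with smooth $\Xi$ for some $3\le n\le11$, or with real analytic $\Xi$ for some $n$? Is the exponent $4/3$ optimal?} We do not settle these.

\subsection{Potentials that lock an irrational slope}
In this subsection $\vP=\ve_1$.

\begin{theorem}\label{corner}
Let $n\ge12$, $\theta\in\{0,1\}^{\mathbb N}$ and $\omega=\omega(\theta)$. There are a negative $\Xi\in C^\infty(\T^n)$ and $\kappa>0$ such that $\oH_\Xi(\ve_1)=0$ and every loop satisfies
\begin{equation}\label{cornerineq}
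\A(\gamma)\ge\kappa\,|z_2-\omega z_1| .
\end{equation}
Moreover, the vectors $\vh_2=\ve_1+\omega\ve_2$ and $\vh_i=\vh_2+\ve_i$, $3\le i\le n$, have stable norm at most $1$ in the metric $-2\Xi\,|dx|^2$.
\end{theorem}

By [TY] such a corner cannot occur in the plane at an irrational slope. The following substitute suffices there.

\begin{proposition}\label{plane}
Let $n\ge2$, let $\omega$ be irrational, and let $s_1,s_2,\dots$ be positive integers. There are a negative $\Xi\in C(\T^n)$ and a constant $C$ such that $\oH_\Xi(\ve_1)=0$ and, for every loop and every $m\ge1$,
$$\A(\gamma)\ge4^{-m}\big(|z_2-\omega z_1|-C|\gamma|/s_m\big).$$
\end{proposition}

\begin{corollary}\label{mather}
For $n\ge12$ there is a conformally flat $C^\infty$ metric on $\T^n$ whose stable norm, and hence whose $\beta$-function, is not differentiable at some completely irrational class.
\end{corollary}

\begin{corollary}\label{fathi}
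For $n\ge12$ and any positive sequence $r_j\to0$, there is $\Xi\in C^\infty(\T^n)$ with $\limsup_j\|h_j-h\|_\infty/r_j=\infty$. Thus Fathi's convergence theorem has no rate among smooth potentials.
\end{corollary}

\section{Proof of the main results}
\subsection{Two auxiliary results}
\begin{lemma}\label{stretch}
If $t\ge\tau>0$, then $S(t)\le2S(\tau)+C(t-\tau)^2/t$.
\end{lemma}
\begin{proof}
For a loop of duration $\tau$ put $K=\frac12\int|\dot\gamma|^2$ and $M=\int(\oH-\Xi)\in[0,C\tau]$. Reparametrized linearly to duration $\rho\tau$, the loop has action
$$K/\rho+M\rho-\vP\cdot z=\A_*+(\sqrt K-\rho\sqrt M)^2/\rho .$$
Here $\A_*=2\sqrt{KM}-\vP\cdot z$ is the infimum over $\rho>0$, so $\A_*\ge0$. For $\rho=t/\tau\ge1$ the last term is at most $2(\sqrt K-\sqrt M)^2+2M(\rho-1)^2/\rho$. The action is therefore at most $2\A(\gamma)+C(t-\tau)^2/t$.
\end{proof}

\begin{lemma}\label{zero}
Let $u\in C^1(\R^n)$ with $u-x_1$ periodic. Suppose that $\frac12|\nabla u|^2+\Xi\le0$, with equality along a solution $\gamma:[0,\infty)\to\R^n$ of $\dot\gamma=\nabla u(\gamma)$. Then $\oH_\Xi(\ve_1)=0$.
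\end{lemma}
\begin{proof}
The choice $\phi=u-x_1$ in (\ref{infmax}) gives $\oH\le0$. For any other $\phi$, let $H_\phi$ be the maximum in (\ref{infmax}). Along $\gamma$,
$$(\ve_1+\nabla\phi)\cdot\dot\gamma\le\tfrac12|\dot\gamma|^2-\Xi+H_\phi=\nabla u\cdot\dot\gamma+H_\phi .$$
Since $x_1+\phi-u$ is bounded, integration gives $H_\phi\ge0$.
\end{proof}

\subsection{Proof of Theorem~\ref{upper}}
By (\ref{cycles}), $0\le jTE_j\le S(jT)$, so it suffices to show that $S(t)\to0$. Fix $\delta>0$. Let $\mathcal R$ be the set of $\tau\ge1$ such that $\gamma_0(s)$ and $\gamma_0(s+\tau)$ are within distance $\delta$ in $\T^n$ for some $s$.

The set $\mathcal R$ has bounded gaps. Otherwise, starting from $t_1=0$, we could choose $t_{k+1}\ge t_k+1$ with $[t_{k+1}-t_k,t_{k+1}]$ disjoint from $\mathcal R$. The points $\gamma_0(t_k)$ would then be pairwise more than $\delta$ apart, contradicting compactness.

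For $\tau\in\mathcal R$, the corresponding arc of $\gamma_0$ has action at most $C\delta$, because $v$ is Lipschitz. Close it by a linear correction on its last unit of time. This gives $S(\tau)\le C\delta+o_\Xi(\delta)$, where $o_\Xi$ is the modulus of continuity of $\Xi$. By Lemma~\ref{stretch}, $\limsup_tS(t)\le2C\delta+2o_\Xi(\delta)$. Let $\delta\to0$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{low}}
If $\oH=\max\Xi$, constant loops give $S\equiv0$. So assume $\oH>\max\Xi$. Equality in (\ref{dom}) gives, for the lift of $\gamma_0$,
\begin{equation}\label{speed}
(\oH-\max\Xi)(t'-t)\le C|\gamma_0(t')-\gamma_0(t)| .
\end{equation}

(i) By (\ref{speed}), $\gamma_0$ goes around the circle, so it contains a loop of zero action and some duration $\tau>0$. Then $S(k\tau)=0$ for all $k$, and Lemma~\ref{stretch} gives $S(t)\le C/t$ for large $t$. Hence $E_j=O(j^{-2})$.

For optimality take $\Xi=0$ and $\vP T=1/2$. Then $S(iT)=1/(8iT)$ for odd $i$. If $j$ is odd, some cycle has odd length, so $E_j\ge1/(8j^2T^2)$.

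(ii) By (\ref{speed}), the $\delta$-neighbourhood in $\T^2$ of each arc $\gamma_0([2k,2k+1])$ has area at least $c\delta$ for small $\delta$. For large $s$ and $\delta=C/s$, two of these neighbourhoods with $0\le2k\le s-1$ must meet. This gives times $t_1,t_2$ with $1\le t_2-t_1\le s$ and $\gamma_0(t_2)+\xi=\gamma_0(t_1)$ in $\T^2$, where $|\xi|\le C/s$.

Add $(1-|t-t_2|)_+\xi$ to $\gamma_0$. Let $\Delta^-$ and $\Delta^+$ be the changes of action on $[t_2-1,t_2]$ and $[t_2,t_2+1]$. Since $\gamma_0$ is a minimizer and $\Xi\in C^2$, we have $\Delta^-+\Delta^+\le C|\xi|^2$. Inequality (\ref{dom}) for the new curve on $[t_2,t_2+1]$ gives $v(\gamma_0(t_2))-v(\gamma_0(t_1))\le\Delta^+$. On $[t_1,t_2]$ the new curve is a loop, with action
$$v(\gamma_0(t_2))-v(\gamma_0(t_1))+\Delta^-\le C/s^2 .$$

Repeating this loop gives a duration in $[s/2,s]$ and action at most $C/s$. Take $s=iT$ and use Lemma~\ref{stretch} to round the duration up to a multiple of $T$. Thus for every large integer $i$ there is an integer $i'\in[i/2,i]$ with $S(i'T)\le C/i$.

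Start from $i_0=j$, put $i_{k+1}=i_k-i_k'$, and stop when $i_k\le j^{1/3}$. Since $i_{k+1}\le i_k/2$, the loops obtained have total action at most $Cj^{-1/3}$. Absorb the remainder into the first loop by Lemma~\ref{stretch}, at an extra cost of at most $Cj^{2/3}/j$. By (\ref{cycles}), $jE_j\le Cj^{-1/3}$. \hfill$\Box$

\subsection{A machine with three piles}
\paragraph{Cards and piles.}
A {\it card} carries a flag $\mathsf f\in\{0,1\}$, a pointer $\ell\in\{\pm1\}$, a bit $b\in\{0,1\}$, and two counters $a\in\{0,\dots,2B-1\}$ and $a'\in\{0,\dots,5\}$. There are $96B\le L^3$ possible cards.

Let $Q=[0,1]^3$, with the sup norm. For each card $X$ choose a homothety $\psi_X$ of ratio $1/\lambda$, so that the cubes $\psi_X(Q)$ lie in the interior of $Q$ and are at mutual distance at least $1/\lambda$. This is possible because $\lambda=2L+1$.

A {\it pile} is a point $y$ of some $\psi_X(Q)$, and $X$ is its {\it top card}. To remove the top card, apply $\psi_X^{-1}$. To add a card $X$, apply $\psi_X$. To rewrite the top card from $X$ to $X'$, apply the translation $\psi_{X'}\psi_X^{-1}$. An infinite sequence of cards defines the {\it genuine} pile $\bigcap_k\psi_{X_1}\cdots\psi_{X_k}(Q)$.

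\paragraph{Moves.}
A {\it withdrawal} from a card yields $(c,c')=(\lfloor a/B\rfloor,\lfloor a'/3\rfloor)\in\{0,1\}^2$ and replaces $(a,a')$ by $(a-Bc,a'-3c')$.

The piles stand on three pegs indexed by $\Z/3\Z$. Suppose a card $X$ {\it moves} in the direction $d=\pm1$ onto a pile with top card $Y$. Its flag is switched, and one of two things happens.
\begin{itemize}
\item If the old flag was $0$, the move is a {\it departure}. The pointer of $X$ is set to $-d$.
\item If the old flag was $1$, the move is a {\it landing}. The card $X$ copies the pointer of $Y$, withdraws $(c,c')$ from $Y$, and adds $(c+2b(X),\,c'+2b(X))$ to its own counters.
\end{itemize}
A move is illegal if a counter leaves its range.

\paragraph{Steps and runs.}
A {\it state} consists of three piles $y_0,y_1,y_2$ and one further card, the {\it leader}, held above a peg $p$. A {\it step} with orientation $\epsilon=\pm1$ has three parts.
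\begin{enumerate}
\item The leader moves in the direction $\epsilon$ onto the pile at $p'=p+\epsilon$. It stays above that pile and is not added to it.
\item A withdrawal is made from the leader. Its yield $(g,g')$ is the {\it output} of the step.
\item With $\ell$ the current pointer of the leader, the top card at $p'+\ell$ is removed, moves in the direction $\ell$, and is added to the pile at $p'+2\ell=p'-\ell$.
\end{enumerate}
A step reads the three top cards and no others.

A {\it run} of length $N$ is a sequence of states at times $0,\dots,N-1$ whose steps are legal and have a common orientation. We require that the state at time $t+1$ has the peg and the leader produced by step $t$, and that its piles are within $e_t$ of the points produced by step $t$. The {\it energy} of the run is $\sum_te_t^2$. The run is {\it exact} if all $e_t=0$.

The machine is self-similar in the following sense.

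\begin{lemma}\label{derived}
Consider a run of length $2M$, orientation $\epsilon$ and energy less than $\lambda^{-2}$, whose leader begins with a departure. Then there is a {\rm derived run} of length $M$, orientation $-\epsilon$ and energy at most $6$. Its $m$-th output is the pair withdrawn by the original leader in its landing at step $2m+1$. If the run is exact, so is the derived run.
\end{lemma}
\begin{proof}
Every $e_t$ is less than $1/\lambda$, so an error cannot change a top card. Let the leader be above $p$ at time $2m$. Put $p^\pm=p\pm\epsilon$, and let $Z$ be the top card of $y_p(2m)$.

In step $2m$ the leader departs to $p^+$ and its pointer becomes $-\epsilon$. Hence $Z$ moves in the direction $-\epsilon$ onto $y_{p^-}(2m)$. In step $2m+1$ the leader goes to $p^++\epsilon=p^-$ and lands on $Z$. It withdraws from $Z$ and copies its pointer. This pointer then dictates a move between the piles $y_p(2m+1)$ and $y_{p^+}(2m+1)$.

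The move of $Z$, the withdrawal from $Z$ and this last move form one step with orientation $-\epsilon$. That step starts from the state with leader $Z$ above $p$ and with piles
$$y_{p^-}(2m),\qquad y_p(2m+1),\qquad y_{p^+}(2m+1).$$
We take this as the $m$-th derived state.

At time $2m+2$ the original leader is above $p^-$ with flag $0$, and the card below it is still $Z$. So the next derived state has the correct peg and leader. Its piles are $y_{p^+}(2m+2)$, $y_{p^-}(2m+3)$ and $y_p(2m+3)$. We compare them with the points produced by the derived step.

At $p^-$, the errors $e_{2m}$ and $e_{2m+1}$ are multiplied by $\lambda$ when $Z$ is removed in step $2m+2$, and then $e_{2m+2}$ is added. At $p^+$ the error is at most $e_{2m+1}$. At $p$ it is at most $e_{2m+1}+e_{2m+2}$, since the departure in step $2m+2$ does not alter that pile. So we may take
$$\tilde e_m=\lambda(e_{2m}+e_{2m+1}+e_{2m+2}),$$
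and then $\sum\tilde e_m^2\le6\lambda^2\sum e_t^2\le6$.
\end{proof}

\begin{lemma}\label{exact}
For each $\theta$ there is an infinite exact run, with orientation $+1$ and genuine piles, such that for all $N$
$$\Big|\sum_{t<N}(g_t-\omega(\theta))\Big|\le4,\qquad\Big|\sum_{t<N}(g'_t-\omega'(\theta))\Big|\le4 .$$
\end{lemma}
\begin{proof}
Let $X_k$ have flag $0$, bit $\theta_k$, zero counters and any pointer. Take $X_1$ as the leader above peg $0$, and the pile $X_2,X_3,\dots$ on peg $0$. Put any genuine piles on the other pegs.

The counters do not influence the motion of the cards, so we first ignore them. The motion then continues forever. Number the moves $1,2,\dots$, two in each step. By the proof of Lemma~\ref{derived}, $X_1$ always lands on $X_2$. The even-numbered moves form the motion of the same kind of initial state, with leader $X_2$ and the opposite orientation. By induction, $X_k$ makes exactly the moves numbered $2^{k-1}$ modulo $2^k$, alternately departing and landing on $X_{k+1}$. In particular, the number $N_k$ of its landings in the first $N$ steps satisfies $|N_k-2^{-k}N|\le1$.

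Now consider one of the two counters, with base $\beta=B$ or $\beta=3$. Between two moves of $X_k$ there is a withdrawal from it: by part~2 of the step if $k=1$, and by a landing of $X_{k-1}$ if $k>1$. So the counter is less than $\beta$ before each move, and at most $\beta+2\le2\beta-1$ after it. All moves are therefore legal.

Let $\Sigma=\sum_k\beta^{-k}a_k$, where $a_k$ is this counter on $X_k$. Then $0\le\Sigma\le5/2$. A landing of $X_k$ increases $\Sigma$ by $2\theta_k\beta^{-k}$, and an output decreases it by the value of that output. Hence the first $N$ outputs add up to $2\sum_k\theta_k\beta^{-k}N_k-\Sigma$. This is within $1+5/2$ of $2N\sum_k\theta_k(2\beta)^{-k}$.
\end{proof}

The next lemma is the key estimate. It says that a weak control of the second output forces a bounded discrepancy of the first, even in the presence of errors.

\begin{lemma}\label{key}
Let $R\ge7$. Suppose a run has energy less than $\lambda^{-2}$ and
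\begin{equation}\label{hyp}
\Big|\sum_{t\in J}(g_t'-\omega'(\theta))\Big|\le R\sqrt{|J|}\quad\text{for every interval $J$ of steps.}
\end{equation}
Then $\big|\sum_t(g_t-\omega(\theta))\big|\le100R^2$, the sum being over the whole run.
\end{lemma}
\begin{proof}
We use induction on the length, for all $\theta$, $R$ and both orientations at once. Each summand has modulus at most $1$, so runs of length at most $3$ are trivial. Discard at most two steps so that the run has length $2M$ and begins with a departure of the leader. Let $(c_m,c_m')$ be the outputs of the derived run, and let $b$ be the bit of the original leader.

Put $\tilde\theta=(\theta_2,\theta_3,\dots)$. Write $\omega,\omega'$ for the values at $\theta$ and $\tilde\omega,\tilde\omega'$ for those at $\tilde\theta$. Then $2B\omega=2\theta_1+\tilde\omega$ and $6\omega'=2\theta_1+\tilde\omega'$.

Let $I$ be an interval of derived steps and $J$ the corresponding $2|I|$ original steps. During $J$ the leader lands $|I|$ times. The balance of its counters reads
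\begin{align}
B\sum_J(g_t-\omega)&=\sum_I(c_m-\tilde\omega)+2|I|(b-\theta_1)-\Delta a,\label{bal}\\
3\sum_J(g_t'-\omega')&=\sum_I(c_m'-\tilde\omega')+2|I|(b-\theta_1)-\Delta a',\notag
\end{align}
where the increments of the counters satisfy $|\Delta a|<2B$ and $|\Delta a'|\le5$. By (\ref{hyp}),
\begin{equation}\label{newhyp}
\Big|\sum_I(c_m'-\tilde\omega')+2|I|(b-\theta_1)\Big|\le3R\sqrt{2|I|}+5\le5R\sqrt{|I|}.
\end{equation}

Suppose that $b\ne\theta_1$. Since $|c_m'-\tilde\omega'|\le1$, inequality (\ref{newhyp}) for the whole derived run gives $M\le5R\sqrt M$. The original length is then at most $50R^2+2$, and we are done.

Suppose that $b=\theta_1$. Then (\ref{newhyp}) says that the derived run satisfies (\ref{hyp}) with $\tilde\theta$ and $5R$. Cut it into consecutive maximal runs of energy less than $\lambda^{-2}$. Each piece but the last, together with the error that follows it, has energy at least $\lambda^{-2}$. So there are at most $1+6\lambda^2\le7\lambda^2$ pieces. Apply the induction hypothesis to each piece, use (\ref{bal}), and restore the discarded steps. The sum in the lemma is at most
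$$2+2+\frac{7\lambda^2\cdot100\,(5R)^2}{B}\le4+18R^2\le100R^2 .\qedhere$$
\end{proof}

\subsection{Gradient flows with a prescribed return map}
Write the points of $\R^n$ as $(x_1,y)$. A box is a product of compact nondegenerate intervals.

\begin{lemma}\label{embed}
Let $n\ge4$, and let $U_s$ be finitely many disjoint boxes in $(0,1)^{n-1}$. Let $f_s$ be affine maps with positive diagonal linear parts, such that the boxes $f_s(U_s)$ are disjoint and lie in $(0,1)^{n-1}$. Let $m_s\in\Z^{n-1}$. Then there is $u\in C^\infty(\R^n)$, with $u-x_1$ periodic and $\partial_1u>0$, such that the trajectory of $\nabla u$ through $(0,y)$, $y\in U_s$, passes through $(1,f_s(y)+m_s)$.
\end{lemma}
\begin{proof}
We first find smooth functions $G_1,\dots,G_K$ on $\T^{n-1}$ such that the time-one maps of their gradients, lifted and composed, agree with $f_s+m_s$ on $U_s$.

Choose polygonal paths that carry the centres $c_s$ of the $U_s$, one at a time, first to distinct auxiliary points and then to $f_s(c_s)+m_s$. The moving point is to avoid the others modulo $\Z^{n-1}$. Let $G_1=-\mu|y-c_s|^2/2$ near each $U_s$. For large $\mu$, its flow shrinks the boxes so much that they can follow these paths without touching. A translation of one box along a short edge is produced by a function that is linear near the region swept and zero near the other boxes. Finally, near $f_s(U_s)$ let $G_K=\frac12\sum_i\mu_{s,i}(y-f_s(c_s))_i^2$. For suitable $\mu_{s,i}>0$, its flow inflates the shrunken box onto $f_s(U_s)$.

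Next choose smooth $\chi_k\ge0$ with integral $1$, supported in consecutive disjoint closed subintervals of $(0,1)$, and extend them periodically. Let $\varphi^k_\tau$ be the flow of $\dot x=\chi_k(x)$ on $\R$, and set
$$u(x_1,y)=x_1+\sum_k\big(\varphi^k_{G_k(y)}(x_1)-x_1\big).$$
The $k$-th term vanishes off the support of $\chi_k$, so $\partial_1u>0$. The identity $\chi_k(\varphi^k_\tau(x))=\chi_k(x)\,\partial_x\varphi^k_\tau(x)$ gives
\begin{equation}\label{V}
\nabla u=\partial_1u\cdot(1,V),\qquad V(x_1,y)=\sum_k\chi_k(x_1)\nabla G_k(y).
\end{equation}
The trajectories solve $dy/dx_1=V$, and so follow the gradients of $G_1,\dots,G_K$ in turn, each for unit time.
\end{proof}

\subsection{Proof of Theorem~\ref{corner}}
\paragraph{The boxes.}
Write $\omega'=\omega'(\theta)$ and use the orientation $+1$. On $\R^{n-1}$ we take nine coordinates for the three piles, an accumulator $w$, a record $\zeta$, and $n-12$ idle coordinates.

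A {\it control} is a triple $q=(p,X,i)$ consisting of a peg, a leader and an index $i\in\{2,\dots,n\}$. Steps do not change $i$. Choose disjoint compact intervals $H_q$. An {\it instruction} $s$ consists of a control $q$ and three top cards $Y_0,Y_1,Y_2$ for which the step is legal. It determines an output $(g_s,g_s')$ and the next control $q'$. Put
$$U_s=\psi_{Y_0}(Q)\times\psi_{Y_1}(Q)\times\psi_{Y_2}(Q)\times[-5,5]\times H_q\times[-1,1]^{n-12}.$$

The map $f_s$ acts on the piles by the step, adds $g_s'-\omega'$ to $w$, and fixes the idle coordinates. It maps $H_q$ affinely and increasingly onto an interval in the interior of $H_{q'}$. We choose these image intervals to be disjoint for different $s$.

On the three piles, $f_s$ acts by homotheties of ratios $1$, $\lambda$ and $1/\lambda$. So its linear part is positive and diagonal. The $U_s$ are disjoint, and so are their images. Conjugating by a fixed homothety, we place all of them in $(0,1)^{n-1}$. Set $m_s=g_s\ve_2$ if $i=2$, and $m_s=g_s\ve_2+\ve_i$ if $i\ge3$. Let $u$ be given by Lemma~\ref{embed}.

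\paragraph{The potential.}
For each index $i$, represent the initial state of Lemma~\ref{exact} by a point of $\{x_1=0\}$. Take $w$ and the idle coordinates equal to $0$, and $\zeta$ at the middle of its interval. Let $\gamma_i$ be the forward trajectory of $\nabla u$ from this point.

The successive crossings of $\gamma_i$ with $\{x_1\in\Z\}$ reproduce the exact run. The piles are genuine and $|w|\le4$, so the crossings stay in a compact subset of $\bigcup_s\operatorname{int}U_s$. Also $\gamma_i(t)=x_1(t)\vh_i+O(1)$, by Lemma~\ref{exact}.

Let $\mathcal K\subset\T^n$ be the closure of the union of the $\gamma_i$. Its section at $x_1=0$ lies in $\bigcup_s\operatorname{int}U_s$. Choose a smooth $W\ge0$ that vanishes exactly on $\mathcal K$, and put
$$\Xi=-\tfrac12|\nabla u|^2-W<0 .$$
By Lemma~\ref{zero}, $\oH_\Xi(\ve_1)=0$. In the metric $-2\Xi|dx|^2$, the length of an arc of $\gamma_i$ is the increment of $u$, which is the increment of $x_1$ up to a bounded term. Hence $\|\vh_i\|\le1$.

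For any curve put $\eta=\dot\gamma-\nabla u(\gamma)$ and $\mathcal E(\gamma)=\int(\frac12|\eta|^2+W)\,dt$. Completing the square shows that $\A=\mathcal E$ on loops.

\medskip\noindent{\bf Claim.} {\it There are $\varepsilon_0,C_0>0$ such that, along any curve with $\mathcal E\le\varepsilon_0$ and of any duration, the increment of $x_2-\omega x_1$ has modulus at most $C_0$.}

\medskip
The claim implies (\ref{cornerineq}). Indeed, a loop traversed $k$ times can be cut into at most $1+k\A(\gamma)/\varepsilon_0$ arcs with $\mathcal E\le\varepsilon_0$. So $k|z_2-\omega z_1|\le C_0(1+k\A(\gamma)/\varepsilon_0)$. Divide by $k$ and let $k\to\infty$.

\paragraph{Proof of the claim.}
Let $c_0=\min\partial_1u$ and take $\varepsilon_0\le\min(1,c_0)$. For $t<t'$,
$$x_1(t')-x_1(t)\ge c_0(t'-t)-\sqrt{2\varepsilon_0(t'-t)}\ge\tfrac12c_0(t'-t)-1 .$$
Thus $x_1$ never retreats by more than $1$. Let $t_0<\dots<t_N$ be the first times at which $x_1$ reaches the successive integers above its initial value. They divide the curve into arcs of duration at most $4/c_0$, each of bounded displacement. If there are fewer than two such times, the claim follows. Let $\mathcal E_k$ be the value of $\mathcal E$ on $[t_k,t_{k+1}]$.

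First, for $k<N$ the point $y(t_k)$ lies in some box $U_{s_k}$ modulo $\Z^{n-1}$. Otherwise $\gamma(t_k)$ is at distance at least $d_0$ from $\mathcal K$, for a fixed $d_0\in(0,1)$. We have
$$|\gamma(t)-\gamma(t_k)|\le C(t-t_k)+\sqrt{2(t-t_k)} .$$
So for a fixed positive time the curve stays within $d_0/2$ of $\gamma(t_k)$, and this time elapses before $t_{k+1}$. Then $\int W\,dt$ is at least a fixed positive number, which is impossible for small $\varepsilon_0$.

Second, for $t\in[t_k,t_{k+1}]$ slide $\gamma(t)$ along the trajectory of $\nabla u$ to the hyperplane $x_1=x_1(t_k)$, and call the result $\xi(t)$. The sliding covers at most one unit of $x_1$. By (\ref{V}),
$$|\dot\xi|\le C|\dot y-V\dot x_1|\le C|\eta| .$$
Hence $y(t_{k+1})$ is within $C\sqrt{\mathcal E_k}$ of the image of $y(t_k)$ under the return map.

The intervals $H_q$ are disjoint, and all the boxes lie in a compact part of the open unit cube. So, for small $\varepsilon_0$ and $k<N-1$, the control of $s_{k+1}$ is the one produced by $s_k$, and the integer part of $y$ increases by exactly $m_{s_k}$. The states at $t_0,\dots,t_{N-1}$ therefore form a run with errors $e_k=C\sqrt{\mathcal E_k}$. Its energy is at most $C^2\varepsilon_0$, which is less than $\lambda^{-2}$ for small $\varepsilon_0$.

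The accumulator stays in $[-5,5]$, and its errors are also at most $e_k$. Treating the last step of an interval $J$ separately, we get
$$\Big|\sum_{k\in J}(g'_{s_k}-\omega')\Big|\le10+\sum_{k\in J,\ k<N-1}e_k+1\le12\sqrt{|J|}.$$
Lemma~\ref{key} with $R=12$ now bounds $\sum_k(g_{s_k}-\omega)$. Up to bounded terms, $x_1$ increases by $N$ and $x_2$ by $\sum_kg_{s_k}$. This proves the claim and the theorem. \hfill$\Box$

\subsection{Proof of Proposition~\ref{plane}}
All functions below depend on two coordinates $(x,y)=(x_1,x_2)$ only. Put
$$l_k=c_*\sum_{m\ge1}\frac{2^{-m}}{s_m}\Big(1+\frac{|k|}{s_m}\Big)^{-2},\qquad k\in\Z,$$
with $c_*$ chosen so that $\sum l_k=1$. Then $c_*\ge1/3$, so $l_k\ge2^{-m}/(12s_m)$ for $0\le k<s_m$. Also $l_{k+1}/l_k\to1$ as $|k|\to\infty$.

For any positive sequence with sum $1$ and this ratio property, Denjoy's construction [He, Chapter~X] gives a $C^1$ circle diffeomorphism $f$ with rotation number $\omega$ and disjoint open intervals $I_k=f^k(I_0)$ of lengths $l_k$. Let $\mathcal C$ be the complement of their union. We use the same letters for the lifts, with $f$ of translation number $\omega$.

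Choose a smooth $\chi:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. On the strip $[0,1]\times\R$ introduce $C^1$ coordinates $(x,\xi)$ by $y=\xi+\chi(x)(f(\xi)-\xi)$. The curves $\xi=\mathrm{const}$ have slope $\sigma=\chi'(x)(f(\xi)-\xi)$, which is a $C^1$ function. Those with $\xi\in\mathcal C$ form a compact lamination $\mathcal K$ of $\T^2$.

\paragraph{A gradient tangent to $\mathcal K$.}
Solve $\partial_yu_0=\sigma\partial_xu_0$ with $u_0(x,0)=x$ by characteristics. Then $u_0$ is $C^1$, equals $x$ near $x=0$ and $x=1$, and $\nabla u_0$ is a positive multiple of $(1,\sigma)$.

Take a smooth compactly supported $\varrho$ with $\sum_k\varrho(\xi+k)=1$, which is locally constant with value $0$ or $1$ near $\mathcal C$. Such a function exists: let it vary only inside two consecutive lifts of $I_0$. Set
$$u(x,y)=\sum_k\varrho(\xi+k)\,u_0(x,y+k).$$
Then $u-x$ is a $C^1$ function on $\T^2$, and on $\mathcal K$ the field $\nabla u$ is a positive multiple of $(1,\sigma)$.

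\paragraph{Closed forms that are small on $\mathcal K$.}
Let $\Gamma_k$ be a nondecreasing $C^1$ function with $\Gamma_k(\xi+1)=\Gamma_k(\xi)+1$, whose derivative is supported in the lifts of $I_k$ and is at most $2/l_k$. Fix $m$, write $s=s_m$, and put $w=s^{-1}\sum_{k=0}^{s-1}\Gamma_k$. Then $0\le w'\le24\cdot2^m$, and $w'=0$ on $\mathcal C$. Moreover,
$$s(w\circ f-w)=(\Gamma_0\circ f-\Gamma_{s-1})+\sum_{k=1}^{s-1}(\Gamma_k\circ f-\Gamma_{k-1}).$$
The first bracket has oscillation at most $2$. The $k$-th term of the sum is constant off the lifts of $I_{k-1}$, and differs from that constant by at most $1$ on them. Since the $I_k$ are disjoint, $w\circ f-w$ has oscillation at most $4/s$. Its averages along orbits of $f$ tend to $\omega$, so $|w\circ f-w-\omega|\le4/s$.

Define
$$\Theta_m=w(\xi)+\chi(x)\big(w(f(\xi))-w(\xi)-\omega\big).$$
This equals $w(y)$ near $x=0$ and $w(y)-\omega$ near $x=1$. So $\nabla\Theta_m$ is a continuous field on $\T^2$ whose integral along a loop is $z_2-\omega z_1$. With $C$ independent of $m$, we have $|\nabla\Theta_m|\le C2^m$ everywhere and $|\nabla\Theta_m|\le C/s_m$ on $\mathcal K$.

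\paragraph{The potential.}
Set
$$W=\operatorname{dist}(\cdot,\mathcal K)+\sum_m4^{-m}\big(|\nabla\Theta_m|-C/s_m\big)_+,\qquad\Xi=-\tfrac12(|\nabla u|+W)^2 .$$
The series converges uniformly, and $W$ vanishes exactly on $\mathcal K$. So $\Xi$ is continuous and negative. Lemma~\ref{zero}, applied to a leaf of $\mathcal K$, gives $\oH_\Xi(\ve_1)=0$. For a loop,
$$\A(\gamma)\ge\int\big((|\nabla u|+W)|\dot\gamma|-\nabla u\cdot\dot\gamma\big)\ge\int W|\dot\gamma|\ge4^{-m}\big(|z_2-\omega z_1|-C|\gamma|/s_m\big).$$
\hfill$\Box$

\subsection{Proof of Theorem~\ref{lower}}
We choose $k_1=1<k_2<\cdots$ inductively, and write $q_m=(2B)^{k_m}$. Given $k_m$, take $N_m\ge m$ such that $r_j\le4^{-m}/(mq_m)$ for all $j\ge N_m$. Then take $k_{m+1}$ with $q_{m+1}\ge12\,m\,q_mN_m$.

Let $\theta_k=1$ exactly when $k$ is one of the $k_m$, and put $\omega=\omega(\theta)=2\sum_mq_m^{-1}$. Then
$$\omega=p_m/q_m+\delta_m,\qquad p_m\in\Z,\quad0<\delta_m\le3/q_{m+1}.$$
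In particular $\omega$ is irrational.

Take $\Xi$ from Theorem~\ref{corner} if $n\ge12$. Otherwise take it from Proposition~\ref{plane}, with $s_m\ge m/\delta_m$. Put $\rho=\min(-\Xi)>0$. In both cases, for all large $m$, every loop satisfies
\begin{equation}\label{both}
\A(\gamma)\ge4^{-m}\big(|z_2-\omega z_1|-\rho\,\delta_m|\gamma|/8\big).
\end{equation}

We claim that a loop of duration $t\le1/(4q_m\delta_m)$ satisfies
\begin{equation}\label{mean}
\A(\gamma)\ge4^{-m-1}\rho\,\delta_m\,t .
\end{equation}
We may assume that $\A(\gamma)\le\rho t/2$. Then
$$|\gamma|\ge z_1=\int\Big(\frac12|\dot\gamma|^2-\Xi\Big)dt-\A(\gamma)\ge\frac{|\gamma|^2}{2t}+\frac{\rho t}2 .$$
So $\rho t/2\le z_1\le|\gamma|\le2t$, and $z_1\delta_m\le1/(2q_m)$. The number $z_2-z_1p_m/q_m$ is either $0$ or at least $1/q_m$ in modulus. In either case $|z_2-\omega z_1|\ge z_1\delta_m\ge\rho\delta_mt/2$. Now (\ref{both}) gives (\ref{mean}).

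Fix $T$ and put $j_m=\lfloor1/(4q_m\delta_mT)\rfloor$. For $m\ge T$ we have $j_m\ge N_m$ and $j_m\ge1/(8q_m\delta_mT)$. By (\ref{cycles}) and (\ref{mean}), $E_i\ge4^{-m-1}\rho\delta_m$ for all $i\le j_m$, once $m$ is large. Hence
$$\frac{j_m}{r_{j_m}}\min_{i\le j_m}E_i\ge\frac{m\rho}{32T}\longrightarrow\infty .$$
\hfill$\Box$

\subsection{Proof of Corollaries~\ref{mather} and~\ref{fathi}}
Apply Theorem~\ref{corner} with $\omega$ irrational, and use the metric $-2\Xi|dx|^2$. A loop parametrized by $|\dot\gamma|=\sqrt{-2\Xi}$ has action equal to its length in this metric minus $z_1$. So (\ref{cornerineq}) gives
$$\|z\|\ge z_1+\kappa|z_2-\omega z_1|$$
for integer $z$, and then for all $z$ by homogeneity and continuity.

On the cone generated by $\vh_2,\dots,\vh_n$ we have $z_2=\omega z_1$, and $\|z\|\le z_1$ by convexity. At every point of this cone, therefore,
$$\|z+\tau\ve_2\|\ge\|z\|+\kappa|\tau|\qquad(\tau\in\R),$$
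and the norm is not differentiable. The cone has nonempty interior in the hyperplane $z_2=\omega z_1$. Since $\omega$ is irrational, almost every point of that hyperplane is completely irrational. This proves Corollary~\ref{mather}.

For Corollary~\ref{fathi}, take the smooth potential of Theorem~\ref{lower}, with $T=1$, and a point $x$ with $h(x,x)=0$. Then $\|h_j-h\|_\infty\ge h_j(x,x)\ge S(j)\ge jE_j$. \hfill$\Box$

\begin{center}{\bf References}\end{center}
\begin{description}
\item{[Ba]} V. Bangert: {\it Geodesic rays, Busemann functions and monotone twist maps}, Calc. Var. {\bf 2}, 49--63, 1994.
\item{[BER]} J. R. Bitner, G. Ehrlich and E. M. Reingold: {\it Efficient generation of the binary reflected Gray code and its applications}, Comm. ACM {\bf 19}, 517--521, 1976.
\item{[BIK]} D. Burago, S. Ivanov and B. Kleiner: {\it On the structure of the stable norm of periodic metrics}, Math. Res. Lett. {\bf 4}, 791--808, 1997.
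\item{[BQ]} X. Bressaud and A. Quas: {\it Rate of approximation of minimizing measures}, Nonlinearity {\bf 20}, 845--853, 2007.
\item{[CM]} F. Camilli and C. Mendico: {\it A fully discrete variational approximation of Mather measures and sets}, arXiv:2609.15281.
\item{[CZ]} Q. Chen and Z.-X. Zhu: {\it Hyperbolic periodic orbits and optimal $1/t$ convergence of the Lax--Oleinik semigroup}, arXiv:2611.03505.
\item{[DS]} A. Davini and A. Siconolfi: {\it A generalized dynamical approach to the large time behavior of solutions of Hamilton--Jacobi equations}, SIAM J. Math. Anal. {\bf 38}, 478--502, 2006.
\item{[F]} A. Fathi: {\it Sur la convergence du semi-groupe de Lax--Oleinik}, C. R. Acad. Sci. Paris {\bf 327}, 267--270, 1998.
\item{[He]} M. R. Herman: {\it Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES {\bf 49}, 5--233, 1979.
\item{[Man]} R. Ma\~n\'e: {\it On the minimizing measures of Lagrangian dynamical systems}, Nonlinearity {\bf 5}, 623--638, 1992.
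\item{[Mas]} D. Massart: {\it Differentiability of Mather's beta function in low dimensions}, arXiv:0909.3371.
\item{[Mat]} J. N. Mather: {\it Differentiability of the minimal average action as a function of the rotation number}, Bol. Soc. Brasil. Mat. {\bf 21}, 59--70, 1990.
\item{[Mo]} C. Moore: {\it Unpredictability and undecidability in dynamical systems}, Phys. Rev. Lett. {\bf 64}, 2354--2357, 1990.
\item{[SV]} J. Seiferas and P. M. B. Vit\'anyi: {\it Counting is easy}, J. ACM {\bf 35}, 985--1000, 1988.
\item{[TY]} H. V. Tran and Y. Yu: {\it Differentiability of effective fronts in the continuous setting in two dimensions}, arXiv:2203.13807.
\item{[W]} G. Wolansky: {\it Minimizers of Dirichlet functionals on the $n$-torus and the weak KAM theory}, arXiv preprint, February 2007.
\end{description}

\end{document}
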